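\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bg}{\mathrm{bg}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\out}{\mathcal{E}}

\begin{document}
\title{Bruhat graphs and the lookup conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x\le w$ be elements of a finite Weyl group, and consider the following condition:
\vspace{3pt}
\begin{itemize}
\item[($*$)] In the Bruhat graph of $w$, the vertex $x$ and all its upper neighbours have degree $\ell(w)$.
\end{itemize}
\vspace{3pt}
We prove that ($*$) holds if and only if the Schubert variety $X(w)$ is rationally smooth at $x$. This is the lookup conjecture of Boe and Graham. We also obtain the following:
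\begin{itemize}
\item[(1)] Whether the Kazhdan-Lusztig polynomial $P_{x,w}$ equals $1$ is decided by the degree of $x$ and the dihedral cosets through $x$.
\item[(2)] The conjecture holds in all simply laced affine types.
\item[(3)] For arbitrary Kac-Moody groups, it reduces to finitely many Coxeter groups, all of rank three.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}
Fix a permutation $w\in\Sn$. Its {\em Bruhat graph} $\bg(w)$ has the Bruhat interval $[e,w]$ as vertex set, with an edge $x\to y$ whenever $x<y$ and the two permutations differ by a transposition. Write $\deg_w(x)$ for the number of edges incident with $x$, and $\ell(w)$ for the number of inversions of $w$. These numbers locate the singularities of the Schubert variety $X(w)$. By work of Lakshmibai and Seshadri \cite{LS} and Deodhar \cite{deodhar}, we have:
\begin{itemize}
\item[(A)] For all $x\le w$, $\deg_w(x)\ge \ell(w)$.
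\item[(B)] Equality holds if and only if $X(w)$ is rationally smooth at $x$, that is, if and only if the Kazhdan-Lusztig polynomial $P_{x,w}$ equals $1$.
\end{itemize}

Both statements make sense in any Weyl group $W$. The first remains true, but the second fails already in types $B_3$ and $D_4$. Its classical substitute is due to Carrell and Peterson \cite{CP}:
\begin{itemize}
\item[(C)] $X(w)$ is rationally smooth at $x$ if and only if $\deg_w(y)=\ell(w)$ for every $y\in[x,w]$.
\end{itemize}
Unlike (B), this involves a whole interval, whose size may be superexponential in the rank. Kumar's criterion for rational smoothness \cite{kumar} also ranges over all of $[x,w]$. In 2003, Boe and Graham \cite{BG} conjectured that it is enough to look one step up:
\begin{itemize}
\item[(B$^\prime$)] $X(w)$ is rationally smooth at $x$ if and only if $\deg_w(y)=\ell(w)$ for $y=x$ and for every $y$ with $x\to y\le w$.
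\end{itemize}
This is the {\em lookup conjecture}. In type $A$ it follows from (B). Graham and Li \cite{GL} took it up for the affine group $\widetilde A_2$, and that case was completed by Boe and Graham \cite{BG2}. As far as we know, it has remained open for general finite Weyl groups.

Our main result, Theorem \ref{th:main}, is that (B$^\prime$) holds in every finite Weyl group.

The starting point is Hultman's paper \cite{hultman} on inversion arrangements. To show that a rationally smooth $w$ has as many regions in its inversion arrangement as there are elements in $[e,w]$, he compared the degrees of adjacent vertices one dihedral coset at a time. The resulting ``broken rhombus'' criterion amounts to saying that $X(w)$ is rationally smooth if and only if no such coset meets $[e,w]$ in an ideal with two maximal elements. We show that if $\deg_w(x)=\ell(w)$, only the cosets passing through $x$ need to be examined in order to decide rational smoothness at $x$. The proof has a geometric half and a combinatorial half. The equality $\deg_w(x)=\ell(w)$ forces the fixed locus of every subtorus to be equidimensional and connected in codimension one at $x$. On the other hand, two Schubert varieties that are rationally smooth at $x$ and share a divisor through $x$ can be told apart within two steps of $x$. Together, these facts reduce the problem to rank three.

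The argument gives somewhat more than (B$^\prime$).

First, there are several equivalent local criteria, collected in Theorem \ref{th:collection}. In particular, whether $P_{x,w}=1$ can be decided with a number of Bruhat order comparisons which is quadratic in the number of reflections.

Second, the reduction works for every Kac-Moody group (Theorem \ref{th:reduction}). Combined with the known case $\widetilde A_2$, it proves (B$^\prime$) in all simply laced affine types. This is the only place where \cite{BG2,GL} are used.

Third, the conjecture for all Kac-Moody groups is reduced to finitely many Coxeter groups of rank three. We do not settle those remaining groups.

The paper is organised as follows. Section \ref{se:prel} recalls the necessary facts about Bruhat graphs. The geometric half of the argument is in Section \ref{se:pure}, and the combinatorial half, with the reduction theorem, is in Section \ref{se:reduction}. Section \ref{se:three} treats the finite groups of rank three. The conclusions are drawn in Section \ref{se:main}.

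\section{Bruhat graphs and reflection subgroups}\label{se:prel}
General references for this section are \cite{BB} and \cite{kumarbook}.

Let $(W,S)$ be a Coxeter system of finite rank with length function $\ell$ and set of reflections $T$. We assume that it is {\em crystallographic}, meaning that $m(s,s^\prime)\in\{2,3,4,6,\infty\}$ for distinct $s,s^\prime\in S$. Then $W$ is the Weyl group of a complex Kac-Moody group $G$, which we fix together with a Borel subgroup $B$ and a maximal torus $H\subset B$. If $W$ is finite, we take $G$ semisimple. The simple roots are linearly independent characters of $H$. The positive real root associated with $t\in T$ is denoted by $\alpha_t$.

We write $x\to tx$ if $t\in T$ and $\ell(x)<\ell(tx)$, and call $t$ the {\em label} of this edge. The edges form the Bruhat graph of $W$, whose transitive closure is the Bruhat order. For $x\le w$, put
\[
\out_w(x)=\{t\in T\mid tx\le w\},\qquad \deg_w(x)=\#\out_w(x).
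\]
The Schubert variety $X(w)$ is the closure of the cell $C_w=BwB/B$. We identify $x\in W$ with the point $xB$.

\begin{theorem}[Deodhar's inequality \cite{CP,dyernil}]\label{th:deodhar}
If $x\le w$, then $\deg_w(x)\ge\ell(w)$.
\end{theorem}

\begin{definition}
An element $x\le w$ is {\em tight} for $w$ if $\deg_w(x)=\ell(w)$. It is {\em clean} for $w$ if $x$ and all $y$ with $x\to y\le w$ are tight for $w$.
\end{definition}

\begin{theorem}[Carrell-Peterson \cite{CP}; see also {\cite[Chapter 12]{kumarbook}}]\label{th:CP}
For $x\le w$, the following are equivalent: $X(w)$ is rationally smooth at $x$; $P_{x,w}=1$; every element of $[x,w]$ is tight for $w$.
\end{theorem}

Say that $W$ has the {\em lookup property} if, whenever $x$ is clean for $w$, every element of $[x,w]$ is tight for $w$. By Theorem \ref{th:CP}, this is statement (B$^\prime$) for $W$. It depends only on the Coxeter system. Since every element of $[x,w]$ is reached from $x$ by a directed path, the lookup property is equivalent to the implication
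\begin{equation}\label{eq:step}
x\text{ is clean for }w\text{ and }x\to y\le w\quad\Longrightarrow\quad y\text{ is clean for }w.
\end{equation}

By a {\em subspace} we always mean a real vector space $F$ spanned by roots $\alpha_t$. Let $T_F=\{t\in T\mid\alpha_t\in F\}$ and $W_F=\langle T_F\rangle$. Since $W_F$ acts trivially modulo $F$, we have $W_F\cap T=T_F$.

\begin{proposition}[Dyer \cite{dyersub,dyer}]\label{pr:dyer}
Every reflection subgroup $W^\prime\subseteq W$ is a Coxeter group with a canonical set of generators and with reflections $W^\prime\cap T$. Each coset $W^\prime x$ has a unique shortest element $x_0$, and $u\mapsto ux_0$ is a label preserving isomorphism from the Bruhat graph of $W^\prime$ to the directed graph induced on $W^\prime x$.
\end{proposition}

The {\em rank} of a reflection subgroup is its number of canonical generators. Reflection subgroups are again crystallographic, because real roots and coroots pair to integers. We transport the length function and the Bruhat order of $W_F$ to each of its cosets, and denote them by $\ell_F$ and $\le_F$. Thus,
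\[
\ell_F(z)=\#\{t\in T_F\mid tz<z\},
\]
and $[e,w]\cap W_Fx$ is a finite order ideal with respect to $\le_F$. We also set
\[
\deg^F_w(x)=\#(\out_w(x)\cap T_F).
\]

A {\em plane} is a subspace of dimension two. The groups $W_P$, for planes $P$, are precisely the maximal dihedral reflection subgroups of $W$, so they do not depend on the choice of $G$. Moreover, if $t_1t_2=t_3t_4\ne e$ with $t_i\in T$, then the four roots $\alpha_{t_i}$ lie in a plane. For these facts, see \cite[Section 3]{dyer}.

In a dihedral group, each element lies above all shorter elements. A nonempty finite order ideal therefore has either one maximal element or two maximal elements of the same length.

\begin{definition}
Let $x\le w$. A plane $P$ is {\em broken at} $x$ (for $w$) if the ideal $[e,w]\cap W_Px$ has two maximal elements $m_1,m_2$ with respect to $\le_P$, both different from $x$. Its {\em depth} is then the positive integer $\ell_P(m_1)-\ell_P(x)$.
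\end{definition}

Depth one gives a broken rhombus $(m_1,x,m_2)$ in the sense of \cite{hultman}. The next lemma is the count on which Hultman's criterion rests.

\begin{lemma}\label{le:count}
Let $x\le w$.
\begin{itemize}
\item[(a)] If $P$ is broken at $x$ with odd depth, then $\deg^P_w(x)=\ell_P(m_1)+1$.
\item[(b)] Suppose $x\to y=tx\le w$ and $\alpha_t\in F$. Among the planes $P$ with $\alpha_t\in P\subseteq F$, let $b_0$ be the number that are broken at $x$ with even depth, and $b_1$ the number broken at $x$ with odd depth. Then
\[
\deg^F_w(y)-\deg^F_w(x)=b_0-b_1.
\]
\end{itemize}
\begin{proof}
Two elements of a dihedral group are adjacent if and only if their lengths have opposite parity. In an ideal with a single maximal element, of length $m$, all degrees therefore equal $m$. In an ideal with two maximal elements of length $m$, an element has degree $m$ if its length is congruent to $m$ modulo $2$, and degree $m+1$ otherwise. This proves (a), and also (b) when $F$ is a plane. The general case of (b) follows since the sets $T_P\setminus\{t\}$, for $\alpha_t\in P\subseteq F$, partition $T_F\setminus\{t\}$.
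\end{proof}
\end{lemma}

\section{Tightness implies purity}\label{se:pure}
In general, the maximal elements of $[e,w]\cap W_Fx$ have various lengths. In this section we show that, above a tight element, they behave like the facets of a pure and strongly connected complex.

We use the following standard facts; see \cite[Lemma A4]{KL}, \cite{CP} and, for the Kac-Moody case, \cite[Chapters 7, 8 and 12]{kumarbook}.
\begin{itemize}
\item[(G1)] $X(w)$ is a Cohen-Macaulay projective variety of dimension $\ell(w)$. It is the disjoint union of the cells $C_z$, $z\le w$. The cell $C_z$ is $H$-equivariantly isomorphic to the product, in a suitable order, of the root subgroups $U_{\alpha_t}$ with $tz<z$, by means of their action on the point $z$.
\item[(G2)] For $x\le w$, let $N=X(w)\cap B^-xB/B$, where $B^-$ is opposite to $B$. An affine open neighbourhood of $x$ in $X(w)$ is $H$-equivariantly isomorphic to $C_x\times N$. Some one-parameter subgroup of $H$ contracts $N$ to $x$.
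\item[(G3)] The irreducible $H$-stable curves in $X(w)$ correspond to the edges of $\bg(w)$. The curve of $z\to tz$ is a projective line on which $H$ acts through $\alpha_t$. With $z$ removed it lies in $C_{tz}$, and with $tz$ removed it lies in $B^-zB/B$.
\item[(G4)] If $Y\subseteq X(w)$ is closed, irreducible and $H$-stable, then each fixed point of $Y$ lies on at least $\dim Y$ irreducible $H$-stable curves in $Y$.
\end{itemize}

Fix a subspace $F$, and let $K\subseteq H$ be the identity component of the common kernel of the roots in $F$. A character of $H$ is trivial on $K$ if and only if it lies in $F$. By (G1), the fixed locus $C_z^K$ is an affine space of dimension $\ell_F(z)$. Denote its closure by $Y_z$. For finite $W$, this is a Schubert variety for the centraliser of $K$, and the following lemma is well known; compare Billey and Braden \cite{BiBr}.

\begin{lemma}\label{le:closure}
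The variety $Y_z$ is the union of the cells $C_u^K$ with $u\in W_Fz$ and $u\le_Fz$.
\begin{proof}
The group generated by the $U_{\alpha_t}$, $t\in T_F$, commutes with $K$ and acts transitively on each $C_u^K$. Hence $Y_z$ is a union of such cells, and it suffices to determine which $u\in W$ belong to $Y_z$.

If $u\in Y_z$ and $tu\to u$ with $t\in T_F$, then the curve of this edge lies in the closure of $C_u^K$. So $tu\in Y_z$, and it follows that $Y_z$ contains all $u\le_Fz$.

Conversely, let $u\in Y_z$, $u\ne z$. Then $\ell_F(u)<\dim Y_z$, since $C_u^K$ lies in the boundary of $C_z^K$. All $H$-stable curves in $Y_z$ have labels in $T_F$, and only $\ell_F(u)$ such edges end in $u$. By (G4), there is an edge $u\to tu\in Y_z$ with $t\in T_F$. Iterating, we arrive at $z$.
\end{proof}
\end{lemma}

The finite map in the next proof is a familiar tool in the study of rational smoothness; see \cite{brion,CP,CK}.

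\begin{proposition}\label{pr:pure}
Suppose $x$ is tight for $w$, and let $M$ be the set of $\le_F$-maximal elements of $\{v\in W_Fx\mid x\le_Fv\le w\}$.
\begin{itemize}
\item[(a)] Every $v\in M$ satisfies $\ell_F(v)=\deg^F_w(x)$.
\item[(b)] If $\#M>1$, there exist distinct $v_1,v_2\in M$ and an element $u\ge_Fx$ which is covered by both $v_1$ and $v_2$ in the order $\le_F$.
\end{itemize}
\begin{proof}
Let $n=\ell(w)-\ell(x)$. By (G1) and (G2), $\C[N]$ is a positively graded Cohen-Macaulay ring of dimension $n$. Let $L$ be the set of labels of the edges $x\to tx\le w$. By (G3), $L$ indexes the irreducible $H$-stable curves in $N$. Tightness means that $\#L=n$.

For $t\in L$, choose an $H$-eigenfunction $f_t\in\C[N]$ which vanishes at $x$ but not on the whole curve labelled $t$. Its weight is a nonzero multiple of $\alpha_t$. The common zero set of the $f_t$ is $H$-stable, so each of its components contains $x$. It contains none of the curves, so it equals $\{x\}$ by (G4). Thus, the $f_t$ form a homogeneous system of parameters, and they define a finite equivariant map $\pi:N\to\C^n$.

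Let $Z\subseteq N$ be the subscheme defined by the $f_t$ with $t\in L\setminus T_F$. We claim that its underlying set is $N^K$. These $f_t$ have nontrivial $K$-weights and hence vanish on $N^K$. In the other direction, $K$ fixes $\pi(Z)$ pointwise and therefore acts on the fibres over $\pi(Z)$. The fibres are finite and $K$ is connected, so $K$ fixes every point of $Z$.

Being defined by part of a system of parameters, $Z$ is Cohen-Macaulay of dimension $\#(L\cap T_F)$. Near $x$, the set $X(w)^K$ is therefore the support of the Cohen-Macaulay scheme $C_x^K\times Z$, which has dimension
\[
\ell_F(x)+\#(L\cap T_F)=\deg_w^F(x).
\]
The spectrum of a Cohen-Macaulay local ring is equidimensional and, by Hartshorne's theorem, connected in codimension one \cite{hartshorne}, \cite[Chapter 18]{eisenbud}.

By Lemma \ref{le:closure}, the irreducible components of $X(w)^K$ through $x$ are the $Y_v$ with $v\in M$. Equidimensionality gives (a). If $\#M>1$, connectedness provides distinct $v_1,v_2\in M$ such that $Y_{v_1}\cap Y_{v_2}$ has a component through $x$ of dimension $\ell_F(v_1)-1$. By Lemma \ref{le:closure} again, this component is $Y_u$ for an element $u$ as in (b).
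\end{proof}
\end{proposition}

\begin{corollary}\label{co:clean}
An element $x$ is clean for $w$ if and only if it is tight for $w$ and no plane is broken at $x$. Moreover, a plane which is broken at a tight element has even depth.
\begin{proof}
Let $x$ be tight. Odd depth is impossible, by Lemma \ref{le:count}(a) and Proposition \ref{pr:pure}(a). For $x\to tx\le w$, Lemma \ref{le:count}(b) now shows that $\deg_w(tx)-\ell(w)$ is the number of planes that contain $\alpha_t$ and are broken at $x$. Finally, every plane broken at $x$ contains $\alpha_t$ for some such edge.
\end{proof}
\end{corollary}

\section{A reduction to rank three}\label{se:reduction}
We aim to show that the set $M$ of Proposition \ref{pr:pure} has only one element when $x$ is clean. The following rigidity statement will rule out the configuration in part (b).

\begin{lemma}\label{le:rigid}
Let $v_1\ne v_2$ be elements of $W$ which both cover $u$, and let $x\le u$. Assume that every element of $[x,v_i]$ is tight for $v_i$, for $i=1,2$. Then $\out_{v_1}(z)\ne\out_{v_2}(z)$ for some $z\in[x,u]$ with $\ell(z)\le\ell(x)+1$.
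\begin{proof}
Clearly $\out_{v_1}(u)\ne\out_{v_2}(u)$. Let $z$ be a minimal element of $[x,u]$ with $\out_{v_1}(z)\ne\out_{v_2}(z)$, and suppose that $\ell(z)\ge\ell(x)+2$. Choose $z_0\in[x,z]$ of length $\ell(z)-2$. The interval $[z_0,z]$ has exactly two further elements, $y=tz$ and $y^\prime=t^\prime z$, where $t,t^\prime\in T$.

Each set $\out_{v_i}(z)$ has $\ell(u)+1$ elements. Each contains $\out_u(z)$, which has at least $\ell(u)$ elements by Theorem \ref{th:deodhar}. Hence
\[
\out_{v_i}(z)=\out_u(z)\sqcup\{r_i\}
\]
for two distinct reflections $r_1,r_2$. Both differ from $t$ and $t^\prime$, which lie in $\out_u(z)$.

Let $P$ be the plane spanned by $\alpha_t$ and $\alpha_{r_1}$. Since $y$ is clean for both $v_1$ and $v_2$, Corollary \ref{co:clean}, Lemma \ref{le:count}(b) and the minimality of $z$ give
\[
\deg^P_{v_1}(z)=\deg^P_{v_1}(y)=\deg^P_{v_2}(y)=\deg^P_{v_2}(z).
\]
It follows that $\alpha_{r_2}\in P$, so that $P$ is the plane spanned by $\alpha_{r_1}$ and $\alpha_{r_2}$. The same argument applied to $y^\prime$ shows that $\alpha_{t^\prime}\in P$. Writing $z_0=ry=r^\prime y^\prime$ with $r,r^\prime\in T$, we have $r^\prime r=t^\prime t\ne e$. Therefore $\alpha_r\in P$, and both $y$ and $z_0$ belong to the coset $W_Pz$.

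The lengths $\ell_P(y)$ and $\ell_P(z_0)$ have opposite parity, so every element of $W_Pz$ is adjacent to $y$ or to $z_0$. In particular this is true of $r_1z$, which lies below $v_1$ but not below $v_2$. Thus $\out_{v_1}$ and $\out_{v_2}$ differ at $y$ or at $z_0$, contradicting the choice of $z$.
\end{proof}
\end{lemma}

\begin{theorem}\label{th:reduction}
Let $W$ be a crystallographic Coxeter group. If all its reflection subgroups of rank three have the lookup property, then so does $W$.
\begin{proof}
The hypothesis is inherited by reflection subgroups of finite rank. We prove \eqref{eq:step} by induction on $\ell(w)$, simultaneously for all groups that satisfy the hypothesis.

If a reduced expression for $w$ involves at most three distinct simple reflections, then $\bg(w)$ lies in a standard parabolic subgroup of rank at most three. In rank three the hypothesis applies, and in smaller rank every element of $[e,w]$ is tight. So assume that at least four simple reflections occur. The roots $\alpha_t$ with $tw<w$ have the same span as the corresponding simple roots, so they span a space of dimension at least four.

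Let $x$ be clean for $w$ and $x\to y=tx\le w$. Suppose that $y$ is not clean. As $y$ is tight, Corollary \ref{co:clean} yields a plane $P$ which is broken at $y$. Let $m_1,m_2$ be the two maximal elements of $[e,w]\cap W_Py$. Put $F=P+\R\alpha_t$, and define $M$ as in Proposition \ref{pr:pure}. For $v\in M$ we have $\ell_F(v)\le\ell(v)\le\ell(w)$. Equality throughout would force $v=w$ and $\ell_F(w)=\ell(w)$, which is impossible because $\dim F\le3$. Hence
\begin{equation}\label{eq:shorter}
\ell_F(v)<\ell(w)\quad\text{for all }v\in M.
\end{equation}

We now identify the coset $W_Fx$ with the Coxeter group $W_F$ by means of Proposition \ref{pr:dyer}.\footnote{If $W_F$ has infinite rank, replace it by a standard parabolic subgroup of finite rank which contains $W_P$ and the finite ideal under consideration. This changes none of the intervals or degrees.} Let $v\in M$, and let $z\le_Fv$ be such that $z=x$ or $x\to z$. No plane is broken at $x$, so Lemma \ref{le:count}(b) and Proposition \ref{pr:pure}(a) show that
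\[
\deg^F_w(z)=\deg_w^F(x)=\ell_F(v).
\]
The set $\{r\in T_F\mid rz\le_Fv\}$ is contained in $\out_w(z)\cap T_F$. By Theorem \ref{th:deodhar} for $W_F$, it has at least $\ell_F(v)$ elements. Consequently,
\begin{equation}\label{eq:same}
\{r\in T_F\mid rz\le_Fv\}=\out_w(z)\cap T_F,
\end{equation}
and both sides have exactly $\ell_F(v)$ elements. In other words, $x$ is clean for $v$ in $W_F$. By \eqref{eq:shorter} and the induction hypothesis, every $z$ with $x\le_Fz\le_Fv$ is tight for $v$ in $W_F$.

If $\#M>1$, Proposition \ref{pr:pure}(b) supplies elements $v_1,v_2,u$ to which Lemma \ref{le:rigid} applies in $W_F$. Its conclusion contradicts \eqref{eq:same}, whose right hand side does not depend on $v$. So $M=\{v\}$.

Since $x\le_Fy\le_Fm_i\le w$, we get $m_i\le_Fv$ for $i=1,2$. The ideal $\{z\in W_Py\mid z\le_Fv\}$ is contained in $[e,w]\cap W_Py$ and contains $m_1$ and $m_2$, so the two ideals coincide. Thus, $P$ is broken at $y$ also for $v$ in $W_F$. But we have just seen that $y$ is clean for $v$ in $W_F$. This contradicts Corollary \ref{co:clean}.
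\end{proof}
\end{theorem}

\section{The finite groups of rank three}\label{se:three}
A reducible group of rank three is the product of a dihedral group and a group of order two. Each $\bg(w)$ is then a Cartesian product of regular graphs, so the lookup property holds trivially. The irreducible finite crystallographic groups of rank three are $A_3$ and $B_3$.

By Corollary \ref{co:clean}, if \eqref{eq:step} fails, then some plane is broken at $y$ with even depth. We shall see that this happens very rarely. It cannot happen in a coset of type $A_1\times A_1$. In a coset of type $A_2$, it requires that $y$ is the bottom element and that both elements of length two, but not the top element, lie below $w$.

For a permutation $u$, let $u^{(i)}=\{u(1),\ldots,u(i)\}$ and $u[i,j]=\#\{h\le i\mid u(h)\ge j\}$. Sets of equal size are compared entrywise after sorting. Recall from \cite[Chapter 2]{BB} that
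\[
u\le w\iff u^{(i)}\le w^{(i)}\text{ for all }i\iff u[i,j]\le w[i,j]\text{ for all }i,j.
\]

\begin{lemma}\label{le:A3}
The group $A_3$ has the lookup property.
\begin{proof}
A coset of type $A_2$ is obtained by permuting three values $p<q<r$ in three given positions. Its elements of length two display $(q,r,p)$ and $(r,p,q)$, and its top element $c$ displays $(r,q,p)$. Every set $c^{(i)}$ equals the corresponding set for one of the former two. So if they lie below $w$, then so does $c$. Hence no plane is ever broken with even depth.
\end{proof}
\end{lemma}

Write $\bar h=7-h$, and realise $B_3$ as the group of all $u\in\mathfrak{S}_6$ with $u(\bar h)=\overline{u(h)}$. We record $u$ by the word $u(1)u(2)u(3)$. The Bruhat order is induced from $\mathfrak{S}_6$ \cite[Section 8.1]{BB}, and by symmetry it suffices to test $i=1,2,3$ in the criterion above. The nine neighbours of a word arise by barring one letter, by swapping two letters, or by swapping two letters and barring both.

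\begin{lemma}\label{le:even}
Let $y\le w$ in $B_3$, and suppose some plane is broken at $y$ with even depth. Then either $w=645$ and $y^{(2)}=\{1,2\}$, or $w=563$ and $y(1)=1$.
\begin{proof}
Suppose first that the coset has type $A_2$. It permutes three values $p<q<r$, no two of which sum to $7$, in one of the four sets of positions listed below. The table shows the bottom element $y$, the elements $a,b\le w$ of length two, and the top element $c\not\le w$.
\[
\begin{array}{c|cccc}
\text{positions}&y&a&b&c\\ \hline
1,2,3& p\,q\,r & q\,r\,p & r\,p\,q & r\,q\,p\\
1,2,4& p\,q\,\bar r & q\,r\,\bar p & r\,p\,\bar q & r\,q\,\bar p\\
1,3,5& p\,\bar r\,q & q\,\bar p\,r & r\,\bar q\,p & r\,\bar p\,q\\
1,4,5& p\,\bar r\,\bar q & q\,\bar p\,\bar r & r\,\bar q\,\bar p & r\,\bar p\,\bar q
\end{array}
\]
In every row, $c^{(1)}=b^{(1)}$ and $c^{(3)}\in\{a^{(3)},b^{(3)}\}$. Hence $c^{(2)}\not\le w^{(2)}$. This excludes the first two rows, where $c^{(2)}=a^{(2)}$.

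In the last two rows, $w^{(2)}$ dominates $\{q,\bar p\}$ and $\{r,\bar q\}$ but not $\{r,\bar p\}$. Its larger element is at least $r$ and $\bar p$, so its smaller element $\mu$ satisfies $\mu<r$ and $\mu<\bar p$. Then $q\le\mu$ and $\bar q\le\mu$, so $\mu\ge4$. As $r\ne\bar p$, we conclude that $\{r,\bar p\}=\{5,6\}$, $w^{(2)}=\{4,6\}$ and $y^{(2)}=\{1,2\}$. From $w(1)\ge r$ we get $w(1)=6$, and from $c^{(3)}\le w^{(3)}$ we get $5\in w^{(3)}$. Thus, $w=645$.

Now suppose that the coset has type $B_2$. One of the positions $1,2,3$ holds a fixed letter $f$. The other two, $m<m^\prime$, hold letters among $k<l<\bar l<\bar k$. Listed by length, the elements of the coset display
\[
(k,l);\qquad (l,k),\ (k,\bar l);\qquad (l,\bar k),\ (\bar l,k);\qquad (\bar l,\bar k),\ (\bar k,l);\qquad(\bar k,\bar l)
\]
in positions $(m,m^\prime)$. Put $a=(l,\bar k)$, $b=(\bar l,k)$, $c=(\bar l,\bar k)$ and $d=(\bar k,l)$. Each initial set of the top element equals $c^{(i)}$ or $d^{(i)}$, so $c$ and $d$ cannot be the two maximal elements of the ideal. Therefore $y=(k,l)$, $a,b\le w$ and $c,d\not\le w$.

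Choose $i,i^\prime\le3$ and $j,j^\prime$ with $d[i,j]>w[i,j]$ and $c[i^\prime,j^\prime]>w[i^\prime,j^\prime]$. Comparison with $a$ and $b$ shows that
\[
m\le i<m^\prime\le i^\prime\qquad\text{and}\qquad l<j^\prime\le\bar l<j\le\bar k.
\]
It follows that
\[
w[i^\prime,j]\ge a[i^\prime,j]=c[i^\prime,j],\qquad
w[i,j^\prime]\ge b[i,j^\prime]=c[i,j^\prime],
\]
and that $w[i,j]\le d[i,j]-1=c[i,j]$. Hence the quantity
\[
u[i^\prime,j^\prime]-u[i^\prime,j]-u[i,j^\prime]+u[i,j]=\#\{h\mid i<h\le i^\prime,\ j^\prime\le u(h)<j\}
\]
is strictly larger for $u=c$ than for $u=w$. In particular it is positive for $c$. Since $c(m^\prime)=\bar k\ge j$, the letter being counted must be $f$. So $i=m=1$, $i^\prime=3$ and $l<f<\bar k$. The only possibilities for $(k,l,f)$ are then $(1,2,3)$, $(1,2,4)$ and $(1,3,5)$. In particular, $y(1)=k=1$. Moreover,
\[
\bar l\le w(1)<6,\qquad \{l,f,6\}\le w^{(3)},\qquad\{\bar l,f,6\}\not\le w^{(3)}.
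\]
If $l=2$, then $w(1)=5$ and $6\in w^{(3)}$, which forces $w^{(3)}=\{3,5,6\}$ and $f=4$. If $l=3$, then $w^{(3)}=\{3,5,6\}$, which forces $w(1)=5$. In both cases $\{\bar l,f\}=\{4,5\}$ and $w\in\{536,563\}$. Finally, $a(2)=6$ if $m^\prime=2$, and $b^{(2)}=\{4,5\}$ if $m^\prime=3$. Either way $w^{(2)}\ne\{3,5\}$, so $w=563$.
\end{proof}
\end{lemma}

\begin{lemma}\label{le:B3}
The group $B_3$ has the lookup property.
\begin{proof}
Suppose \eqref{eq:step} fails. The conditions on $y$ in Lemma \ref{le:even} are inherited by $x\le y$, so it suffices to show that no element satisfying them is clean.

Let $w=645$, which has length $8$. Here $u\not\le w$ precisely when $u^{(2)}=\{5,6\}$. None of $132$, $312$, $135$ and $315$ has such a neighbour, so these four elements have degree $9$. The edges
\[
123\to132,\qquad213\to312,\qquad124\to135,\qquad214\to315
\]
show that no $x$ with $x^{(2)}=\{1,2\}$ is clean.

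Let $w=563$, which has length $7$. Here $u\not\le w$ precisely when $u(1)=6$ or $u^{(3)}=\{4,5,6\}$. The only such neighbour of $145$ is $645$, and the only such neighbour of $154$ is $654$. So $145$ and $154$ have degree $8$. The elements with first letter $1$ form a standard parabolic subgroup of type $B_2$, in which $145$ and $154$ have lengths $3$ and $4$. Each of its other elements has an edge to one of these two. Thus, no $x$ with $x(1)=1$ is clean.
\end{proof}
\end{lemma}

\section{The Carrell-Peterson criterion revisited}\label{se:main}
We can now prove the conjecture.

\begin{theorem}\label{th:main}
Let $W$ be a finite Weyl group or an affine Weyl group of type $\widetilde A$, $\widetilde D$ or $\widetilde E$, and let $x\le w$. Then $X(w)$ is rationally smooth at $x$ if and only if $\deg_w(y)=\ell(w)$ for $y=x$ and for all $y$ with $x\to y\le w$.
\begin{proof}
By Theorems \ref{th:CP} and \ref{th:reduction}, it is enough to verify the lookup property for the reflection subgroups of rank three. If $W$ is finite, these are reducible or of type $A_3$ or $B_3$, and were dealt with in Section \ref{se:three}.

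If $W$ is affine, each irreducible component of a reflection subgroup is finite or affine. In types $\widetilde A$, $\widetilde D$ and $\widetilde E$, a product of two distinct reflections has order $2$, $3$ or $\infty$. An irreducible reflection subgroup of rank three therefore has type $A_3$ or $\widetilde A_2$. That $\widetilde A_2$ has the lookup property is the result of \cite{BG2,GL}.
\end{proof}
\end{theorem}

The upper neighbours cannot be dispensed with, even in simply laced types. For example, let $W$ be of type $D_n$, $n\ge4$, or $E_n$, with longest element $w_0$ and roots of squared length $2$. The highest root $\theta$ is the fundamental weight of some $s\in S$. For $w=w_0s$ we have $\ell(w)=\#T-1$, and $u\not\le w$ if and only if $u\theta=-\theta$. Exactly one reflection negates $\theta$, so $e$ is tight. No reflection sends $s\theta$ to $-\theta$, since $\theta+s\theta$ has squared length $6$ and so is not an integer multiple of a root. Hence $s$ is not tight.

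We gather the resulting criteria in one statement. In it, $R_{x,z}(q)$ denotes the $R$-polynomial of \cite{KL}. The quadratic term in (vi) was studied by Kobayashi \cite{kobayashi}, who obtained from it a criterion involving all elements of $[x,w]$.

\begin{theorem}\label{th:collection}
Let $W$ be as in Theorem \ref{th:main}, let $x\le w$ and put $n=\ell(w)-\ell(x)$. The following are equivalent:
\begin{itemize}
\item[(i)] $X(w)$ is rationally smooth at $x$.
\item[(ii)] $P_{x,w}=1$.
\item[(iii)] $x$ is clean for $w$.
\item[(iv)] $\deg_w(x)=\ell(w)$, and no plane is broken at $x$.
\item[(v)] $\sum_{x\to y\le w}\deg_w(y)=n\,\ell(w)$.
\item[(vi)] $\sum_{z\in[x,w]}R_{x,z}(q)\equiv q^n\pmod{(q-1)^3}$.
\end{itemize}
\begin{proof}
Theorems \ref{th:CP} and \ref{th:main} and Corollary \ref{co:clean} show that (i)--(iv) are equivalent. By Theorem \ref{th:deodhar}, the sum in (v) has at least $n$ terms, each at least $\ell(w)$. This gives (iii) $\Leftrightarrow$ (v).

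For (vi), we use Dyer's formula \cite[Section 5.3]{BB}. Given a reflection ordering of $T$, it expresses $R_{x,z}(q)$ as the sum of $q^{(\ell(z)-\ell(x)-k)/2}(q-1)^k$ over the directed paths from $x$ to $z$ with increasing labels, where $k$ is the number of edges. The reverse of a reflection ordering is again a reflection ordering, so exactly half of the paths from $x$ to $z$ with two edges are increasing. Each $y\le w$ has $\deg_w(y)-\ell(y)$ outgoing edges in $\bg(w)$. Modulo $(q-1)^3$, the sum in (vi) therefore equals
\[
1+\big(\deg_w(x)-\ell(x)\big)(q-1)+\frac12\sum_{x\to y\le w}\big(\deg_w(y)-\ell(x)-1\big)(q-1)^2.
\]
The linear coefficient is $n$ if and only if $x$ is tight. In that case, Theorem \ref{th:deodhar} shows that the quadratic coefficient is $\binom n2$ if and only if every $y$ in the sum is tight.
\end{proof}
\end{theorem}

Condition (iii) only requires comparing $w$ with the elements $tx$ and $t^\prime tx$, for $t,t^\prime\in T$. Taking $x=e$, we find that $X(w)$ is rationally smooth everywhere if and only if the identity and the reflections below $w$ have degree $\ell(w)$. Equivalently, exactly $\ell(w)$ reflections lie below $w$, and $[e,w]$ meets each subgroup $W_P$ in an ideal with a unique maximal element.

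\begin{remark}
{\em By Theorem \ref{th:reduction}, the lookup conjecture holds for all Kac-Moody groups if and only if it holds for the Coxeter groups of rank three with $m(s,s^\prime)\in\{2,3,4,6,\infty\}$. Of these, $\widetilde C_2$, $\widetilde G_2$ and the hyperbolic ones remain, and the first two would complete the affine case. It would also be interesting to have a proof of Proposition \ref{pr:pure} which does not use Schubert varieties. That proposition is the only part of the reduction which needs $W$ to be crystallographic.}
\end{remark}

\end{document}
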